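# Time scales for subcritical KCM: the spiral and North-East models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kinetically constrained models (KCM) of the subcritical class lose ergodicity at a positive density $q_c$ of facilitating sites, that is, at positive temperature. The universality theory of supercritical and critical KCM does not cover them. We determine how the time scales diverge as $q\downarrow q_c$ for the two standard subcritical models on $\mathbb Z^2$.

For the spiral model, the logarithm of the relaxation time equals the ratio $\xi_\parallel/\xi_\perp$ of the two correlation lengths of oriented percolation, up to powers of $\log(1/(q-q_c))$. This is the law of Vogel–Fulcher type predicted by Toninelli, Biroli and Fisher. For the North-East model, the relaxation time lies between two powers of $1/(q-q_c)$, and at $q_c$ it is at most polynomial in the size of the system. The main new tool is a recursive encoding of droplets by very small sets of infections, in which form they can be grown and moved.

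## 1. Introduction

### 1.1. Kinetically constrained models

An *update family* $\mathcal U$ is a finite collection of finite subsets of $\mathbb Z^2\setminus\{0\}$, called *rules*. Each site of $\mathbb Z^2$ is either *infected* or *healthy*. Let $c_x$ be the indicator that $x+U$ is fully infected for some $U\in\mathcal U$. In the $\mathcal U$-KCM, each site $x$ with $c_x=1$ is resampled at rate one, becoming infected with probability $q$ and healthy with probability $p=1-q$. The corresponding product measure $\mu$ is reversible, and the Dirichlet form is
$$\mathcal D(f)=\sum_x\mu\big(c_x\operatorname{Var}_x(f)\big),$$
where $\operatorname{Var}_x$ is the variance in the state of $x$.

We study two time scales. The *relaxation time* $T_{\rm rel}$ is the best constant such that $\operatorname{Var}(f)\le T_{\rm rel}\mathcal D(f)$ for all local $f$. The *infection time* $\tau_0$ is the first time at which the origin is infected. We write $\mathbb P_\mu,\mathbb E_\mu$ for the law and expectation of the stationary process.

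### 1.2. Bootstrap percolation and subcritical families

In $\mathcal U$-bootstrap percolation, all sites with $c_x=1$ become infected at each integer time, and no site heals. Let $\tau_0^{\rm BP}$ be the infection time of the origin in this process. Bollobás, Smith and Uzzell [5] divided update families into supercritical, critical and subcritical ones.

In the first two classes, the KCM time scales diverge only as $q\to0$, and the divergence is well understood [24, 25]. For critical families, Hartarsky, Martinelli and Toninelli [19] and Hartarsky, Marêché and Toninelli [18] showed that $\log\log\mathbb E_\mu(\tau_0)$ is asymptotically either once or twice its bootstrap counterpart. The logarithmic corrections were found in [16, 17].

Subcritical families instead freeze at some $q_c>0$ [2, 6], and so have an ideal glass transition. There are two standard examples.

- The **North-East model** has the single rule $\{(1,0),(0,1)\}$.
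- For the **spiral model** [27, 28], let $\rho(x,y)=(-y,x)$ and $E=\{(0,1),(1,1)\}$. The four rules are $U_i=\rho^iE\cup\rho^{i+1}E$, $0\le i\le3$. In particular,
$$U_0=\{(1,1),(0,1),(-1,1),(-1,0)\},\qquad U_1=\{(-1,1),(-1,0),(-1,-1),(0,-1)\}.$$

In both cases $q_c=1-p_c$, where $p_c\in[1/2,1)$ is the threshold of oriented site percolation. We place the latter on $\mathbb L=\{(x,t)\in\mathbb Z^2:x+t\text{ even}\}$ and call $x$ the *column* and $t$ the *level*. Paths have steps $(\pm1,1)$. A path is *healthy* if all its sites are healthy, and *open* if all except possibly the first are.

Let $\theta_n$ and $\kappa_n$ be the probabilities that an open path from the origin reaches level $n$ and column $n$ respectively. Both sequences are supermultiplicative. We may therefore define the *correlation lengths* by
$$\xi_\parallel^{-1}=-\lim_n\tfrac1n\log\theta_n,\qquad \xi_\perp^{-1}=-\lim_n\tfrac1n\log\kappa_n,$$
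and we have
$$\theta_n\le e^{-n/\xi_\parallel},\qquad\kappa_n\le e^{-n/\xi_\perp}.\tag{1.1}$$

### 1.3. Main results

Throughout the paper we set
$$\varepsilon=q-q_c,\qquad\ell=\log(1/\varepsilon),\qquad\Psi=\xi_\parallel/\xi_\perp .$$

**Theorem 1.** *Consider the spiral model. There are $c,C>0$ such that, for all small $\varepsilon>0$ and each $T\in\{\mu(\tau_0^{\rm BP}),\mathbb E_\mu(\tau_0),T_{\rm rel}\}$,*
$$c\,\Psi/\ell\le\log T\le C\,\Psi\ell^6,\qquad\varepsilon^{-c}\le\Psi\le\varepsilon^{-C}.$$
*In particular,*
$$\lim_{q\downarrow q_c}\frac{\log\log T}{\log(\xi_\parallel/\xi_\perp)}=1.$$
*Moreover, $\mathbb P_\mu(\tau_0>e^{c\Psi/\ell})\ge c$.*

The last statement says that a fraction of the sites bounded away from zero stays frozen up to this time scale. If the critical exponents $\nu_\parallel,\nu_\perp$ of the correlation lengths exist, the theorem gives
$$T_{\rm rel}=\exp\big((q-q_c)^{-(\nu_\parallel-\nu_\perp)+o(1)}\big).$$
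Numerically, $\nu_\parallel-\nu_\perp\approx0.637$ [20]. This is the divergence proposed in [28] (see also [4]). The theorem itself needs no assumption on the exponents.

Although it has the same critical point, the North-East model behaves quite differently.

**Theorem 2.** *Consider the North-East model. There are $c,C>0$ such that, for all small $\varepsilon>0$,*
$$\varepsilon^{-c}\le\mathbb E_\mu(\tau_0)\le T_{\rm rel}/q\le\varepsilon^{-C}.$$
*At $q=q_c$, the relaxation time on $\{1,\dots,n\}^2$ with infected boundary condition is at most $n^C$ for all $n\ge2$.*

Let us compare these statements with earlier work. For spiral bootstrap percolation, Toninelli and Biroli [27] identified $q_c$. Assuming a conjecture on the anisotropy of oriented percolation, they also proved that the transition is discontinuous and that the crossover length grows at least as a stretched exponential. Our lower bound in Theorem 1 is a version of their construction.

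Finiteness of $T_{\rm rel}$ for $q>q_c$ was proved in [6] for the North-East model (see also [21]) and in [7] for the spiral model. Those arguments infect entire regions of size at least $\xi_\parallel$, so they cannot give either of our upper bounds. The mixing results [9, 10, 12] for the North-East model concern fixed $q>q_c$. Power laws at the transition were obtained on trees in [8]. To our knowledge, the form of the divergence had not been established for any subcritical KCM on a lattice.

On the percolation side we need a box-crossing property. It is due to Duminil-Copin, Tassion and Teixeira [13] for critical oriented bond percolation, together with its consequences for the width of clusters. We need it for site percolation and uniformly in $p\le p_c$, so we include a direct proof.

### 1.4. Organisation of the paper

Section 2 explains the mechanisms informally. Section 3 collects the percolation estimates and two standard KCM tools. Section 4 contains the encoding of droplets, and Theorem 1 is deduced in Section 5. Theorem 2 is proved in Section 6, independently of Sections 4 and 5. Open problems are discussed in Section 7, and the box-crossing property is proved in the Appendix.

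## 2. Some heuristics behind Theorems 1 and 2

Nothing in this section is used in the proofs.

In the spiral model, a healthy path with steps in $E$, or with steps in $\rho E$, can be eroded only from its ends. Near $q_c$, the long paths of these two kinds run in two perpendicular directions. They form a network of mesh $\xi_\perp$, whose lines have breaks at spacing $\xi_\parallel$ and protect each other where they cross.

A hole in the network can pass the next line only if that line has a break along the side of the hole. A critical droplet therefore has side $\xi_\parallel$ and meets about $\Psi$ lines. Cutting them all costs roughly $e^{-\Psi}$. This is the picture of [28].

The difficulty is to show that the KCM can move such a droplet at a comparable cost. In [19] a droplet is represented by an infected frame. Here a frame would cost $e^{-\xi_\parallel}$, which is far too much. We represent a droplet instead by a *key*: a small infected nucleus, together with one infection on each line that has to be cut at each scale.

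A key generates the droplet under bootstrap percolation, but running that process would again create too many infections. We therefore simulate the growth without ever infecting the growing droplet. Each intermediate droplet is covered by boundedly many droplets of half the size, and only their keys are infected. An East-like strategy lets us store only logarithmically many intermediate droplets at a time. As a result, the cost increases *additively* when the scale doubles.

For the North-East model we follow the idea, used by Lubetzky and Sly [23] for the critical Ising model, that crossing estimates allow one to halve a box at the price of a constant factor. Halving the height is always possible. Halving the width requires a barrier of infections to be present already, and some configurations have none. We deal with this through a Poincaré inequality whose constant depends on the configuration.

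## 3. Notation and preliminaries

We always take $p\in[p_c/2,p_c]$. The constants $c,C>0$ are absolute and may change from line to line. Statements involving $\varepsilon$ are for small $\varepsilon>0$. "Increasing" refers to the set of healthy sites, and $\mu_A$ denotes averaging over the sites of $A$. For the Harris and BK inequalities see [15].

### 3.1. Oriented percolation

Two paths in $\mathbb L$ that exchange their left-right order share a site. Hence the pointwise maximum and minimum of two open paths spanning the same levels are open paths.

Let $R_t$ be the rightmost column reached at level $t$ by open paths from $(-\infty,0]\times\{0\}$. Set
$$R_n^*=\sup_{t\le n}R_t,\qquad w_n=\mu(R_n^*)\ge p\qquad(1\le n\le\infty).$$
Restarting from a full half-line at a stopping time $T$ gives $R_{T+t}\le R_T+R'_t$, where $R'$ is a copy of $R$ independent of the past. Since $R_{t+1}\le R_t+1$, for positive integers $k,m$ we obtain
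$$\mu(R_n^*\ge km)\le\mu(R_n^*\ge m)^k,\qquad w_{n+n'}\le w_n+w_{n'}.\tag{3.1}$$
The Markov and Paley–Zygmund inequalities then give, for finite $n$ and an absolute $c_0>0$,
$$\mu(R_n^*\ge\lambda w_n)\le Ce^{-c\lambda},\qquad\mu(R_n^*\ge w_n/2)\ge c_0.\tag{3.2}$$

Let $\sigma(m,n)$ be the probability that an open path joins $[0,m]\times\{0\}$ to level $n$. At $p_c$ we have $\xi_\parallel=\infty$. Indeed, otherwise the expected number of sites reached from the origin at some level would be less than one, also for some $p>p_c$.

**Proposition 3.1** (Box crossing). *Let $n\ge1$ and $\lambda\ge1$.*

*(a) $1-\sigma(\lambda w_n,n)\ge e^{-C\lambda}$.*

*(b) If $n<\xi_\parallel$, then $\sigma(w_n,n)\ge c$. Moreover, a rectangle of width $\lambda w_n$ and height $n$ contains a healthy path from bottom to top with probability at least $1-Ce^{-c\lambda}$.*

The proof is in the Appendix.

**Lemma 3.2.**

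*(a) $w_n\le Cn^{1-c}$.*

*(b) If $p=p_c$ and $N\ge n$, then $w_N\ge c(N/n)^cw_n$.*

*(c) If $p=p_c$, a rectangle of integer width $m\ge w_n$ and height $n$ contains a healthy path between its two vertical sides with probability at most $Ce^{-cm/w_n}$.*

*Proof.* (a) Write $w=w_n$ and take a large constant $\lambda$. Consider two decreasing events: no open path from $[-\lambda w,0]$ reaches level $n$; and no open path from $(-\infty,-\lambda w]$ passes $-w$ by level $n$. By Proposition 3.1(a), (3.2) and Harris' inequality, both occur with probability at least $c$. Thus $\mu(R_n\le-w)\ge c$.

Restarting at level $n$ gives a copy $Z$ of $R_n^*$, independent of the first $n$ levels, such that
$$R_{2n}^*\le\max(R_n^*,R_n+Z)\le R_n^*+Z-\min(Z,w)\mathbf 1_{\{R_n\le-w\}}.$$
Taking expectations and using (3.2), we get $w_{2n}\le(2-c)w_n$. This implies (a).

(b) It suffices to find a constant $k$ with $w_{kn}\ge2w_n$ for all $n$. Suppose $w_{kn}<2w_n$. A path from $[0,w_{kn}]$ to level $kn$ either leaves $[-\lambda w_n,\lambda w_n]$, or crosses $k$ independent strips starting from this interval. Hence
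$$\sigma(w_{kn},kn)\le Ce^{-c\lambda}+(1-e^{-C\lambda})^k.$$
For $\lambda$ and then $k$ large, this contradicts Proposition 3.1(b).

(c) A crossing with between $2^k$ and $2^{k+1}$ steps visits a level divisible by $2^k$. From that level, either forwards or backwards, it travels from one side of the central line of the rectangle to the vertical side in the other half. By (3.1), (3.2) and symmetry, the required probability is at most
$$C\sum_{k:\,2^k\le n}n2^{-k}\exp(-cm/w_{2^k}).$$
Now use (b). ∎

**Lemma 3.3.**

*(a) $c/\varepsilon\le\xi_\parallel\le\varepsilon^{-C}$. Consequently, for a suitable constant $C_*$ and $n_*=\lceil C_*\xi_\parallel\ell\rceil$, we have $\theta_n\le n^{-4}$ for all $n\ge n_*$.*

*(b) $w_\infty\le C\xi_\perp\ell$, and $n/w_n\le C\Psi\ell$ for all $n\le n_*$.*

*(c) $\varepsilon^{-c}\le\Psi\le C\xi_\parallel$.*

*Proof.* (a) Thinning the healthy sites gives $\theta_n(p)\ge(p/p_c)^n\theta_n(p_c)$. This yields the lower bound.

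For the upper bound we use an argument from [14]. For a set $A$ of sites at level $t\le n$, let $r(A)$ be the rightmost column reached from $A$ at level $n$. If $A$ is infinite with maximum $x$, then
$$r(A)-r(A\setminus\{x\})=\big(r(\{x\})-r(A\setminus\{x\})\big)^+\ge r((-\infty,x])-r((-\infty,x-2]).$$
The right-hand side has mean $2$.

Now lower the density from $p_c$ to $p$ one level at a time. At each level, the rightmost site reached is removed with probability at least $\varepsilon$, so the mean of $R_n$ drops by at least $2\varepsilon$. By Lemma 3.2(a), $\mu(R_n)\le Cn^{1-c}-2\varepsilon n$.

If $n<\xi_\parallel$, Proposition 3.1(b) also gives $\mu(R_n)\ge-Cw_n\ge-Cn^{1-c}$. Every such $n$ thus satisfies $n^c\le C/\varepsilon$. The last assertion follows from (1.1).

(b) Since $p^m\le\kappa_m\le\theta_m$, we have $c\le\xi_\perp\le\xi_\parallel$. By (3.1), $\kappa_{km}\le\mu(R^*_\infty\ge m)^k$. Letting $k\to\infty$ and using (1.1), we get
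$$e^{-m/\xi_\perp}\le\mu(R_\infty^*\ge m)\le\sum_{k\ge m}\kappa_k\le C\xi_\perp e^{-m/\xi_\perp}.$$
Summing over $m$ gives $c\xi_\perp\le w_\infty\le C\xi_\perp\ell$. Furthermore,
$$w_\infty-w_{n_*}\le\sum_{t>n_*}\mu(R_t\ge1)\le\sum_{t>n_*}t\theta_t=o(1),$$
so $w_{n_*}\ge c\xi_\perp$. For $n\le n_*$, subadditivity gives $n/w_n\le2n_*/w_{n_*}\le C\Psi\ell$.

(c) The upper bound holds because $\xi_\perp\ge c$. For the lower bound, combine (a) with $cn_*^c\le n_*/w_{n_*}\le C\Psi\ell$. ∎

**Lemma 3.4** (Small cuts). *Fix $r\ge1$ consecutive sites of a level. Let $X$ be the least size of a set meeting every healthy path with $r$ steps that starts at one of them. Then*
$$\mu(X=0)\ge e^{-C\Psi\ell},\qquad\mu(X\ge M)\le e^{-cM}\quad\text{for integers }M\ge C\Psi\ell.$$

*Proof.* The starting sites can be split into $m\le C\Psi\ell$ groups, each of which starts such a path with probability at most $1-c$. For $r\le n_*$, use intervals of length $w_r$, Proposition 3.1(a) and Lemma 3.3(b). For $r>n_*$ a single group suffices, since $r\theta_r\le1/2$.

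The first bound now follows from Harris' inequality. By Menger's theorem, $X\ge M$ implies that there are $M$ disjoint paths. By the BK inequality, this has probability at most $\binom{M+m}{m}(1-c)^M$. The second bound follows. ∎

### 3.2. Some KCM tools

For both models,
$$\mathbb P_\mu\big(\tau_0\ge\tau_0^{\rm BP}/50\,\big|\,\text{initial configuration}\big)\ge\tfrac12,\qquad\mathbb E_\mu(\tau_0)\le T_{\rm rel}/q.\tag{3.3}$$
The second inequality is standard (see [1] and [25, Section 2.2]). For the first (cf. [26, Lemma 4.3]), suppose $\tau_0^{\rm BP}=n\ge1$. Infecting the origin by time $t$ requires $n$ clocks to ring in order along one of at most $8^n$ chains of sites. This has probability at most $(8t)^n/n!$, which is at most $1/2$ for $t=n/50$.

The next lemma is a special case of a result of Martinelli and Toninelli [26]. We include a short proof.

**Lemma 3.5.** *Let $\prec$ be a translation invariant total order on the lattice, and let $\Delta$ be a finite set of sites $\succ0$. Suppose that each event $\mathcal G_x$ depends only on $x+\Delta$ and satisfies $(|\Delta|+1)\mu(\mathcal G_x^c)\le1/4$. Then for all local $f$,*
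$$\operatorname{Var}(f)\le4\sum_x\mu\big(\mathbf 1_{\mathcal G_x}\operatorname{Var}_x(f)\big).$$

*Proof.* Set $f_x=f-\mu_x(f)$, $A_x=\{y:y\succ x\}$ and $B_x=A_x\setminus(x+\Delta)$. Expand $f$ in the orthonormal product basis, which is indexed by finite sets $S$. Grouping the terms according to $\max S$ gives $\operatorname{Var}(f)=\sum_x\|\mu_{A_x}(f_x)\|_2^2$.

Write $f_x=\mathbf 1_{\mathcal G_x}f_x+\mathbf 1_{\mathcal G_x^c}f_x$. The Jensen and Cauchy–Schwarz inequalities give
$$\|\mu_{A_x}(f_x)\|_2^2\le2\mu\big(\mathbf 1_{\mathcal G_x}\operatorname{Var}_x(f)\big)+2\mu(\mathcal G_x^c)\|\mu_{B_x}(f_x)\|_2^2.$$
A set $S$ contributes to $\mu_{B_x}(f_x)$ only if $\max S\in x+(\Delta\cup\{0\})$. The last terms therefore sum to at most $\operatorname{Var}(f)/2$. ∎

## 4. The core of the proof

### 4.1. Roadmap

This section concerns the spiral model and is entirely deterministic. We describe the creation of additional infections by a token game, and we take octagons as droplets. Theorem 4.5 states that every site of an octagon can be reached from a small key using few tokens. After four geometric lemmas, we prove it by induction on the size of the octagon.

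### 4.2. Setup

Fix a finite set $\Delta\subset\mathbb Z^2$, a configuration on $\Delta$ with infected set $I$, and integers $L\ge100$ and $M\ge1$.

A *path of type $i$* is a path with steps in $\rho^iE$. The map $(x,y)\mapsto(2x-y,y)$ identifies paths of type $0$ with paths in $\mathbb L$. Section 3.1 thus applies to each type.

**Definition 4.1** (Tame configurations). A *gate* of type $i$ and size $r$ is a translate of $\rho^i(\{1,\dots,r\}\times\{0\})$. A *cut* for this gate is a set meeting every healthy path in $\Delta$ of type $i$ with $r$ steps that starts in the gate. The configuration is *tame* if every gate of size at most $L$ has a cut with at most $M$ sites.

**Definition 4.2** (Token game). Let $S\subset\Delta$. Tokens are placed on sites of $\Delta$, possibly several on one site. A site is *active* if it lies in $I\cup S$ or carries a token. A *move* adds or removes one token at a site $z$. It is allowed if, without that token, either $z$ is active or some $z+U_i$ is entirely active.

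We write $S\vdash_kS'$ if, for every $z\in S'$, allowed moves lead from no tokens to a single token at $z$, with at most $k$ tokens present at any time.

Moves are reversible, and they remain allowed if tokens are added or $S$ is enlarged. Part (b) below is the classical strategy for reversible pebbling and for the East model [3, 11].

**Lemma 4.3.**

*(a) If $S\vdash_kS'$ and $S\cup S'\vdash_lS''$, then $S\vdash_{k+l+4}S''$.*

*(b) If $|S_i|\le s$ and $S\cup S_{i-1}\vdash_kS_i$ for $1\le i\le m$, then $S\cup S_0\vdash_{k+s(1+\lceil\log_2m\rceil)}S_m$.*

*Proof.* (a) Each move of the second game relies on at most four sites of $S'$. Place tokens on these sites one after the other using the first game, make the move, and undo the placement.

(b) We show by induction that, within the stated budget, one can *fill* $S_m$. This means placing one token on each of its sites and leaving no other token. The case $m=1$ is clear. In general, fill $S_{\lceil m/2\rceil}$, use these tokens to fill $S_m$, and undo the first stage. Each halving of $m$ costs at most $s$ further tokens. Finally, replace $S_m$ by any one of its sites. ∎

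**Definition 4.4** (Octagons and growth sequences). Set $u=(2,-1)$ and $W(z)=z+\{(x,y):x\le0,\ x\le y\}$. For $m\ge100$, an *$m$-octagon* is a set
$$P=v+\bigcap_{i=0}^3\rho^iW(z_i),\qquad v,z_i\in\mathbb Z^2,\quad\|z_i-mu\|_\infty\le m/20.$$
Its four vertices $v+\rho^iz_i$ are called its *corners*. We identify a polygon with its set of lattice points. For $m\ge1$, the choice $v=0$, $z_i=mu$ gives
$$O_m=\{(x,y):|x|,|y|\le2m,\ |x\pm y|\le3m\}.$$

A *step* adds $(0,1)$, $(-1,-1)$ or $(1,0)$ to one of the $z_i$. The first two kinds of step shrink the octagon. The third is called an *advance*.

A *growth sequence of scale $n$* is a sequence of at most $L^3$ octagons in $\Delta$, each obtained from the previous one by a step, and each an $m$-octagon for some $m\le n$. Its *toll* is the set of healthy sites onto which a corner advances.

An $m$-octagon has eight sides, each at least $4m/5$ lattice steps long.

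### 4.3. Key step

**Theorem 4.5.** *There is an absolute constant $C$ such that the following holds for every tame configuration, with $g=CM\log^3L$.*

*(a) If $n\le L$ and $v+O_n\subset\Delta$, there is a key $K(v,n)\subset v+O_n$ with at most $CM\log L$ sites such that $K(v,n)\vdash_gv+O_n$.*

*(b) If $P_0,\dots,P_k$ is a growth sequence of scale $L$ with empty toll, then $P_0\vdash_gP_k$.*

*The tokens stay in $v+O_n$ in case (a), and in $\bigcup_iP_i$ in case (b).*

### 4.4. Geometric lemmas

By rotation invariance, it suffices to treat corner $0$ in each proof.

**Lemma 4.6** (One step). *If $P,P'$ are consecutive in a growth sequence of scale $L$ with toll $K$, then $P\cup K\vdash_{C\log L}P'$, with tokens in $P'$.*

*Proof.* Only advances need attention. The new corner $z'$ lies in $I\cup K$. The set $P'\setminus P$ consists of the vertical and diagonal sides of $P'$ that meet at $z'$.

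If $z\ne z'$ is on the vertical side, then $z+U_1\subset P\cup\{z-(0,1)\}$. If $z\ne z'$ is on the diagonal side, then $z+U_0\subset P\cup\{z+(1,1)\}$. Apply Lemma 4.3(b) to the successive sites of each side. ∎

**Lemma 4.7** (Covering). *An $n$-octagon $P$ is the union of at most $C$ lattice translates of $O_m$, where $m=\lfloor n/2\rfloor$.*

*Proof.* Each side of $P$ is longer than the corresponding side of $O_m$. Thus $P=P'+O_m$ for a convex lattice polygon $P'$ with the same side directions. Mark the vertices of $P'$ and boundedly many other lattice points of $\partial P'$, so that consecutive marks are at most $m$ lattice steps apart.

The octagon $O_m$ is the Minkowski sum of four segments, one in each side direction, each at least $m$ steps long. Its translates by the marks therefore cover $\partial P'+O_m$.

If $z\in P$ is not yet covered, then $z-O_m$ meets $P'$ but not $\partial P'$, and so it lies in $P'$. It contains a point of $m\mathbb Z^2$. Hence it suffices to add the translates by the points of $m\mathbb Z^2\cap P'$. ∎

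**Lemma 4.8** (Moving a corner). *Let $X$ be a cut for the gate $z+\{1,\dots,r\}\times\{0\}$ of type $0$. Then a sequence of steps leads from $z$ to $z+(r,0)$ inside*
$$z+\{(x,y):0\le y\le r,\ 0\le x\le y+r\}$$
*without advancing onto a healthy site of $\Delta\setminus X$.*

*Proof.* Take $z=0$ and consider the points of the trapezoid that can be reached in this way. They include its left side. If they include a point with $x=y+r$, we finish with steps $(-1,-1)$.

Otherwise, let $h(y)<y+r$ be the largest abscissa reached in row $y$. Every site $(h(y)+1,y)$ is then a healthy site of $\Delta\setminus X$. The two shrinking steps give $h(y)\le h(y+1)\le h(y)+1$. These sites thus form a path of type $0$ with $r$ steps that starts in the gate, which contradicts the choice of $X$. ∎

**Lemma 4.9** (Inflation). *Let $1\le j\le m/100$, $m\le L$ and $v+O_{m+3j}\subset\Delta$. There are four gates of size $3j$, depending only on $v,m,j$, with the following property. For any choice of cuts for them, there is a growth sequence from $v+O_m$ to $v+O_{m+j}$ whose toll lies in the union of these cuts. It consists of at most $120j^2$ $m$-octagons contained in $v+O_{m+3j}$.*

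*Proof.* Move the four corners one after the other. For each corner, make $j$ steps $(-1,-1)$ and then apply Lemma 4.8 with $r=3j$, erasing loops. The total displacement is $ju$. Throughout the motion, $\|z_i-mu\|_\infty\le5j\le m/20$ and $W(z_i)\subset W((m+3j)u)$. ∎

### 4.5. Reduction step

*Proof of Theorem 4.5.* We first construct the keys. For $n\le100$, let $K(v,n)$ be the set of healthy sites of $v+O_n$.

For $n>100$, start from $v+O_{100}$. As long as the current size $m$ is at most $n-3$, apply Lemma 4.9 with
$$j=\lfloor\min(m/100,(n-m)/3)\rfloor$$
and with cuts of minimal size. This takes at most $C\log L$ inflations.

At most two unit increments of $m$ then remain. Perform each of them by one step $(-1,-1)$ and three advances at every corner. We call the at most $24$ sites involved in these advances *exceptional*.

We have obtained a growth sequence from $v+O_{100}$ to $v+O_n$ inside $v+O_n$. Let $K(v,n)$ consist of its toll and the healthy sites of $v+O_{100}$. By tameness, $|K(v,n)|\le s:=CM\log L$.

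Let $\gamma(n)$ be the least number such that $K(v,m)\vdash_{\gamma(n)}v+O_m$, with tokens in $v+O_m$, whenever $m\le n$ and $v+O_m\subset\Delta$. Clearly $\gamma(100)\le1$.

We claim that every growth sequence $P_0,\dots,P_k$ of scale $n\le L$ with toll $K$ satisfies
$$K\cup P_0\ \vdash_{\gamma(\lfloor n/2\rfloor)+Cs\log L}\ P_k,\tag{4.1}$$
with tokens in $\bigcup_iP_i$. To see this, cover $P_i$ as in Lemma 4.7, and let $S_i\subset P_i$ be the union of the keys of the covering octagons. Then
$$|S_i|\le Cs,\qquad S_i\vdash_{\gamma(\lfloor n/2\rfloor)}P_i.$$
By Lemmas 4.6 and 4.3(a),
$$K\cup S_i\ \vdash_{\gamma(\lfloor n/2\rfloor)+C\log L}\ P_{i+1}\supset S_{i+1}.$$
For any $z\in P_k$, apply Lemma 4.3(b) to the sequence $S_0,\dots,S_k,\{z\}$. Since $k\le L^3$ and $S_0\subset P_0$, this proves (4.1).

Applying (4.1) to the sequence that defines $K(v,n)$, we get
$$\gamma(n)\le\gamma(\lfloor n/2\rfloor)+Cs\log L.$$
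Hence $\gamma(L)\le Cs\log^2L$, which proves (a). Part (b) then follows from (4.1). ∎

**Remark 4.10.** The gates and the exceptional sites used above do not depend on the configuration. The key is empty if $v+O_{100}$ and the exceptional sites are infected and each of these gates has an empty cut.

## 5. Proof of Theorem 1

### 5.1. Roadmap

The bounds on $\Psi$ are contained in Lemma 3.3. By (3.3), it remains to prove
$$T_{\rm rel}\le e^{C\Psi\ell^6}\tag{5.1}$$
and
$$\mu\big(\tau_0^{\rm BP}>e^{c\Psi/\ell}\big)\ge c.\tag{5.2}$$

For (5.1), we show that a long tube to the left of the origin is likely to contain an octagon with an empty key. We transport this octagon to the origin and apply Lemma 3.5. For (5.2), we build a network of healthy paths that protect each other, following [27].

### 5.2. Upper bound

**Step (a): the good event.** For large constants $C_1\ll C_2$, set
$$j=\lceil\xi_\parallel^3\rceil,\qquad L=1000j,\qquad D=\lceil e^{C_1\Psi\ell^2}\rceil,\qquad M=\lceil C_2\Psi\ell^2\rceil.$$
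Note that $\log L\le C\ell$. Let $v_a=(-a,0)$ and
$$\Delta=\big([-D,-1]\times[-4L,4L]\big)\cup\big(\{0\}\times[-j,-1]\big).$$
Let $\mathcal G$ be the event, depending only on $\Delta$, that all of the following hold.

1. The configuration is tame.
2. No healthy path of any type in $\Delta$ has $3j$ steps.
3. The segment $\{0\}\times[-j,-1]$ contains an infection.
4. For some integer $a\in[5L,D-5L]$, the conditions of Remark 4.10 hold for $K(v_a,L)$.

By Lemma 3.4, condition 1 fails with probability at most $CDL^3e^{-cM}$. By (1.1), condition 2 fails with probability at most $4|\Delta|e^{-3\xi_\parallel^2}$. Condition 3 fails with probability $p^j$.

For a fixed $a$, the requirements of condition 4 have probability at least $e^{-C\Psi\ell^2}$, by Lemma 3.4 and Harris' inequality. They are independent for values of $a$ spaced by $10L$. Condition 4 therefore fails with probability at most $e^{-\sqrt D}$.

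Since $\Psi\ell^2=o(\xi_\parallel^2)$, we conclude that $(|\Delta|+1)\mu(\mathcal G^c)\le1/4$.

**Step (b): transporting the key.** Fix $\omega\in\mathcal G$ and set $a_0=2L+6j+1$. For $a_0\le a\le D-4L$, we have $v_a+O_{L+3j}\subset\Delta$.

By condition 2, the gates in Lemma 4.9 with $m=L$ have empty cuts. Theorem 4.5(b) therefore gives $v_a+O_L\vdash_gv_a+O_{L+j}$. The latter octagon contains $v_{a\pm1}+O_L$. By Theorem 4.5(a) and Lemma 4.3(a), for indices in this range we have
$$K(v_a,L)\vdash_{2g+4}K(v_{a\pm1},L).$$

Start at the empty key provided by condition 4. Given one token on each site of $K(v_a,L)$, first fill $K(v_{a-1},L)$, and then use the new tokens to remove the old ones. Repeating this, we fill $K(v_{a_0},L)$ with at most $Cg$ tokens present at any time.

**Step (c): reaching the origin.** Corner $0$ of $v_{a_0}+O_L$ is at $(-1-6j,-L)$. Move it by Lemma 4.8, with $r=6j$ and the empty cut, and stop when it first reaches column $-1$. This is a growth sequence in $\Delta$ with empty toll. Its last octagon $P$ contains $\{-1\}\times[-L+6j,L-6j]$.

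Next, move up column $0$ from the infection given by condition 3, using the rule $U_1$. Lemma 4.3(b) gives $P\vdash_{C\log L}U_1$. Combining this with Theorem 4.5 and Lemma 4.3(a), we can place tokens on all four sites of $U_1$.

The whole game uses at most $k:=Cg\le C\Psi\ell^5$ tokens at a time, and at each time they lie in a square of side $10L$.

Now regard the sites carrying tokens as infected. Each move either leaves the configuration unchanged or is a legal KCM flip, and no move relies on the origin. At the end of the game the origin can be flipped. We flip it and then play the game backwards.

**Step (d): canonical paths.** Write $\omega^A$ for the configuration $\omega$ flipped on the set $A$. We have joined every $\omega\in\mathcal G$ to $\omega^{\{0\}}$ by legal flips, through configurations $\omega^A$ with $A$ in a deterministic family $\mathcal A$ satisfying
$$|A|\le k+1,\qquad|\mathcal A|\le2|\Delta|(CL^2)^k\le e^{C\Psi\ell^6}.$$
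After erasing loops, each path has length at most $|\mathcal A|$. Since $p$ and $q$ are bounded away from zero, flipping a set $A$ changes the measure by a factor at most $C^{k+1}$. The Cauchy–Schwarz inequality therefore gives
$$\mu\big(\mathbf 1_{\mathcal G}\operatorname{Var}_0(f)\big)\le C^{k+2}|\mathcal A|^2\sum_{z\in\Delta\cup\{0\}}\mu\big(c_z\operatorname{Var}_z(f)\big).$$
Sum this over translates. Then apply Lemma 3.5 with the order in which $(x,y)\succ0$ when either $x<0$, or $x=0$ and $y<0$. This proves (5.1).

### 5.3. Lower bound

Let $n_0$ be a large constant. For $z\in\mathbb Z^2$, set
$$n(z)=\min\big\{\max\{\lfloor\|z\|/100\rfloor,n_0\},\lfloor\xi_\parallel/3\rfloor\big\}.$$
Let $\mathcal E_z$ be the event that, for both $i=0$ and $i=1$, the parallelogram
$$z+\rho^i\{(x,y):|y|\le n(z),\ |2x-y|\le n(z)/50\}$$
contains a healthy path $\pi^i_z$ of type $i$ joining its short sides.

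By Proposition 3.1(b), $\mu(\mathcal E_z^c)\le Ce^{-cn/w_{2n}}$, where $n=n(z)$. By Lemma 3.2(a), this is at most $Ce^{-cn^c}$. When $n=\lfloor\xi_\parallel/3\rfloor$, it is also at most $Ce^{-c\Psi/\ell}$, by Lemma 3.3(b). For bounded $n$, the probability $\mu(\mathcal E_z)$ is bounded below.

Set $D'=e^{c'\Psi/\ell}$ with $c'$ small. By Harris' inequality, with probability at least $c$ all the events $\mathcal E_z$ with $\|z\|\le D'$ occur. Assume that they do. Call the part of $\pi_z^i$ within distance $n(z)/4$ of $z$ a *core* at $z$.

**Claim 5.1.** *Let $\|z\|\le D'-\xi_\parallel$. If the cores at all sites within distance $\xi_\parallel$ of $z$ are healthy at bootstrap time $t$, then the cores at $z$ are healthy at time $t+1$.*

*Proof.* By symmetry it suffices to consider $\pi_z^0$. Let $z^\pm$ be the sites closest to $z\pm n(z)(1/4,1/2)$. The axes of the two types of parallelogram are perpendicular, and $n(z^\pm)/n(z)\in[0.98,1.02]$. Hence, as planar curves, the cores of $\pi^1_{z^\pm}$ meet $\pi_z^0$, one on each side of its core.

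At each of these two meetings, either the paths share a site, or a step from some $y$ to $y+(1,1)$ crosses a step between $y+(1,0)$ and $y+(0,1)$. In the first case, we truncate $\pi_z^0$ at the common site. In the second case, we truncate it using the step from $y$ to $y+(0,1)$ at the upper end, or the step from $y+(1,0)$ to $y+(1,1)$ at the lower end.

We obtain an initially healthy path of type $0$. Its interior contains the core of $\pi_z^0$, and its endpoints are healthy at time $t$. Every rule contains $E$ or $-E$, so an interior site cannot become infected while both its neighbours on the path are healthy. The claim follows. ∎

By induction, the cores at the origin are healthy at time $\lfloor D'/\xi_\parallel\rfloor$. They lie within distance $n_0$ of the origin. Translation invariance therefore gives $\mu(\tau_0^{\rm BP}\ge D'/\xi_\parallel)\ge c$. Since $\log\xi_\parallel\le C\ell=o(\Psi/\ell)$, this proves (5.2), and with it Theorem 1. ∎

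## 6. Proof of Theorem 2

### 6.1. Setup

We place the North-East model on $\mathbb L$, so that a site $z$ can be updated when both sites $z+(\pm1,1)$ are infected.

The lower bound is immediate. For $n<\xi_\parallel$, Proposition 3.1(b) and Lemma 3.2(a) give $\theta_n\ge c/w_n\ge cn^{c-1}$. Thus
$$\mu(\tau_0^{\rm BP})\ge p\sum_n\theta_n\ge c\,\xi_\parallel^c,$$
and we conclude by Lemma 3.3(a) and (3.3).

In the rest of this section, $w_n$ denotes its value at $p_c$. By monotonicity, Proposition 3.1(a) and Lemma 3.2(c) hold with this $w_n$ for all $p\le p_c$.

For $F\subset\mathbb L$, configurations on $F$ are extended by infections outside $F$, and $\mathcal D_F$ denotes the corresponding Dirichlet form. An *$m\times n$ box* is the set of sites lying in $m$ consecutive columns and $n$ consecutive levels.

**Theorem 6.1** (Weighted Poincaré inequality). *There are constants $b,C\ge1$ with the following property. For every $m\times n$ box $Q$, there is an increasing function $Y_Q\ge1$ of the configuration in $Q$ such that $\mu(Y_Q)\le(2mn)^C$ and*
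$$\mu_F\Big(\frac{(f-\operatorname{med}f)^2}{Y_Q^b}\Big)\le\mathcal D_F(f)\tag{6.1}$$
*for all $F\subset Q$ and all functions $f$ of the configuration in $F$. Here $\operatorname{med}f$ is a median of $f$ under $\mu_F$.*

We first explain how (6.1) is used inside a larger system. Let $F_0\subset F\cap Q$, where $F\subset\mathbb L$ is now arbitrary. Call $z\in F_0$ *free in $F_0$* if no open path from $z$ leaves $F_0$. Let $F'$ be the set of free sites.

Each upper neighbour of a free site is free or infected. An open path leaving $F_0$ contains no free site before its exit. Consequently, $F'$ is unchanged when the configuration on $F'$ is modified. Conditionally on $F'$ and on the configuration outside it, the law on $F'$ is thus $\mu_{F'}$, and the constraints in $F'$ are those with infected boundary condition.

Let $\bar f$ be a median of $f$ under this conditional law, and set
$$h=\frac{(f-\bar f)^2}{Y_Q(\omega|_{F_0})^b}.$$
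Applying (6.1) to $F'$ and using the monotonicity of $Y_Q$, we obtain
$$\mu_F(h)\le\sum_{z\in F_0}\mu_F\big(c_z\operatorname{Var}_z(f)\big).\tag{6.2}$$
Moreover, if $\omega$ and $\omega'$ differ only on free sites, they have the same value of $\bar f$. Hence
$$|f(\omega)-f(\omega')|\le\big(hY_Q^b\big)^{1/2}(\omega)+\big(hY_Q^b\big)^{1/2}(\omega').\tag{6.3}$$

### 6.2. Proof of Theorem 6.1

**Step (a): the weights.** Fix a large constant $\lambda_0$. The constants $\delta>0$ (small) and $b,C_0$ (large) are chosen below.

If $n\ge3$, let $Q^+$ and $Q^-$ be obtained from $Q$ by deleting its lowest and its highest $\lfloor n/3\rfloor$ levels respectively. Set
$$V_Q=\sum_{Q'\in\{Q^+,Q^-\}}\ \sum_{A\in\{\varnothing,Q^+,Q\}}\mu_A(Y_{Q'}).$$
If $n\le2$, set $V_Q=1$.

Call $Q$ *wide* if $m\ge\lambda_0w_n$. Split the columns of a wide box into five consecutive groups $Q_1,\dots,Q_5$, each with at least $\lfloor m/5\rfloor$ columns. Write $Q_{123}=Q_1\cup Q_2\cup Q_3$, and so on. Set
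$$H_Q=\sum_{Q'\in\{Q_{1234},Q_{2345}\}}\ \sum_{A\in\{\varnothing,Q_{123},Q_{345},Q\}}\mu_A(Y_{Q'}).$$
Let $\mathcal H_i$ be the event that a healthy path in $Q_i$ joins its two extreme columns. By Lemma 3.2(c),
$$\mu(\mathcal H_i)\le\min\big(1/8,e^{-cm/w_n}\big).\tag{6.4}$$

For a wide box, let $\mathcal B_Q=\mathcal H_2\cap\mathcal H_4$. For any other box, let $\mathcal B_Q$ be the sure event. Define recursively
$$Y_Q=\begin{cases}C_0e^{\delta m/w_n}V_Q&\text{on }\mathcal B_Q,\\ C_0\min\big(e^{\delta m/w_n}V_Q,\,H_Q\big)&\text{otherwise.}\end{cases}\tag{6.5}$$
By induction, $Y_Q$ is increasing.

**Step (b): proof of (6.1).** If $n\le2$, the chain on $F$ is irreducible and has at most $2^{m+1}$ states. Canonical paths bound its relaxation time by $e^{Cm}$. Since $\mu_F((f-\operatorname{med}f)^2)\le2\operatorname{Var}(f)$, inequality (6.1) holds once $\delta b$ is large.

For $n\ge3$ we argue by induction on $m+n$. Let $\omega,\omega'$ be independent with law $\mu_F$. We join them by one of the following routes.

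*Vertical route.* Let $\mathcal C$ be the event that no healthy path in $Q$ joins the lowest level of $Q^+$ to $Q\setminus Q^-$. It is decreasing and depends only on $Q^+$. By Proposition 3.1(a) and (3.1), $\mu_F(\mathcal C)\ge e^{-C(1+m/w_n)}$.

Starting from $\omega$, perform three moves:

1. Replace the configuration on $Q^+$ by an independent sample conditioned on $\mathcal C$.
2. Copy $\omega'$ onto $Q\setminus Q^+$.
3. Copy $\omega'$ onto $Q^+$.

The first and third moves change only sites that are free in $F\cap Q^+$. Thanks to $\mathcal C$, the second changes only sites that are free in $F\cap Q^-$.

*Horizontal routes.* Suppose that $Q$ is wide, $\omega\notin\mathcal H_4$ and $\omega'\notin\mathcal H_2$. Copy $\omega'$ onto $Q_{123}$, and then onto the rest of $Q$. These two moves change only sites that are free in $F\cap Q_{1234}$ and in $F\cap Q_{2345}$ respectively. There is a mirror route when $\omega\notin\mathcal H_2$ and $\omega'\notin\mathcal H_4$.

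Fix a route and apply (6.3) to each of its moves. This gives
$$(f(\omega)-f(\omega'))^2\le6Z^b\,\Sigma,$$
where $Z$ is the sum of the at most six weights that appear, and $\Sigma$ is the sum of the corresponding values of $h$.

On the vertical route, each configuration has density at most $\mu_F(\mathcal C)^{-1}$ with respect to $\mu_F$. Using (6.2) for the first bound and Harris' inequality for the second, we get
$$\mathbb E(\Sigma)\le6\mu_F(\mathcal C)^{-1}\mathcal D_F(f),\qquad\mathbb E(Z\mid\omega)\le6V_Q(\omega).$$
On a horizontal route, $Z$ and $\Sigma$ are defined for all $\omega,\omega'$, and similarly
$$\mathbb E(\Sigma)\le6\mathcal D_F(f),\qquad\mathbb E(Z\mid\omega)\le6H_Q(\omega).$$

Now condition on a configuration $\omega$ for which the route is available. Then:

- $|f(\omega)-f(\omega')|\ge|f(\omega)-\operatorname{med}f|$ with probability at least $1/2$;
- $Z\le4\mathbb E(Z\mid\omega)$ with probability at least $3/4$;
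- the condition on $\omega'$, if there is one, holds with probability at least $7/8$.

All three events occur together with probability at least $1/8$. Therefore
$$\frac{(f(\omega)-\operatorname{med}f)^2}{(4\mathbb E(Z\mid\omega))^b}\le48\,\mathbb E(\Sigma\mid\omega).$$
Integrate this over $\omega$ and sum over the three routes. For $C_0$ and $\delta b$ large, the factor $(C_0e^{\delta m/w_n})^b$ absorbs $\mu_F(\mathcal C)^{-1}$, and (6.5) yields (6.1).

**Step (c): the mean of the weight.** By (6.5),
$$Y_Q\le C_0\big(e^{\delta m/w_n}\mathbf 1_{\mathcal B_Q}V_Q+H_Q\big),$$
where the last term is present only for wide boxes. Iterate this inequality. Each step reduces the width or the height by a constant factor, so the depth is at most $d=C\log(2mn)$ and there are at most $C^d$ terms.

Each term corresponds to deterministic boxes $Q^{(0)}\supset Q^{(1)}\supset\cdots$, of sizes $m_i\times n_i$, and deterministic sets $A_i$. Its expectation is at most
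$$C_0^d\ \mathbb E\Big[\prod_{i\text{ vertical}}e^{\delta m_i/w_{n_i}}\mathbf 1_{\mathcal B_{Q^{(i)}}}(\omega^i)\Big].\tag{6.6}$$
Here $\omega^0$ has law $\mu$, and $\omega^{i+1}$ is obtained from $\omega^i$ by resampling $A_i$. In particular, the histories $(\omega^i_z)_i$ of distinct sites $z$ are independent.

Group the vertical steps according to their width. Let $u_k$ be the value of $m_i/w_{n_i}$ at the last vertical step having the $k$-th width, with $u_k=0$ if there is no such step. By Lemma 3.2(b), the exponential factors in (6.6) have product at most $\exp(C\delta\sum_ku_k)$.

If $u_k\ge\lambda_0$, the indicator at that step requires crossings of both the second and the fourth group of columns. After $r$ further horizontal steps, with $r$ an absolute constant, the current box is too narrow to meet both groups. Select the crossing of a group that it avoids, or either crossing if the sequence ends earlier.

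For $k$ in a fixed residue class modulo $r$, the selected crossings lie in disjoint sets of columns, and so they are independent. Choose the class with the largest sum of these $u_k$. By (6.4), all the indicators equal one with probability at most
$$\exp\Big(-\frac cr\sum_{k:\,u_k\ge\lambda_0}u_k\Big).$$
For $\delta$ small, (6.6) is thus at most $C^d$. Hence $\mu(Y_Q)\le(2mn)^C$. We choose $\delta$ first and then $b$, which completes the proof. ∎

### 6.3. Conclusion

Take $n=n_*$ from Lemma 3.3 and set
$$Q=\mathbb L\cap\big([-n,n]\times[0,n-1]\big),\qquad\Delta=\mathbb L\cap\big([-n,n]\times[1,n]\big),\qquad F_0=\{0\}\cup(Q\cap\Delta).$$
Let $\mathcal G$ be the event that the origin is free in $F_0$ and that $Y_Q(\omega|_{F_0})$, evaluated with the origin healthy, is at most $n^4\mu(Y_Q)$. This event depends only on $\Delta$, and
$$\mu(\mathcal G^c)\le\theta_n+Cn^{-4}\le Cn^{-4}.$$

On $\mathcal G$, the median $\bar f$ does not depend on the state of the origin. Thus (6.2) with $F=\mathbb L$ gives
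$$\mu\big(\mathbf 1_{\mathcal G}\operatorname{Var}_0(f)\big)\le n^C\sum_{z\in F_0}\mu\big(c_z\operatorname{Var}_z(f)\big).$$
Sum over translates and apply Lemma 3.5, ordering the sites by level and then by column. We obtain $T_{\rm rel}\le n_*^C\le\varepsilon^{-C}$.

Finally, let $q=q_c$ and let $F\subset\mathbb L$ be the image of $\{1,\dots,n\}^2$. Repeat the argument in $F$, with $Cn$ in place of $n_*$ and with the translates of $F_0$ intersected with $F$. Open paths have fewer than $2n$ steps, so the freeness condition is automatic. The relaxation time is therefore at most $n^C$. ∎

## 7. Open problems

We have not optimised the powers of $\ell$ in Theorem 1. We expect that $\log T_{\rm rel}$ is comparable to $\xi_\parallel/\xi_\perp$ up to constant factors. The existence of a critical exponent for the North-East relaxation time remains open, as does the existence of $\nu_\parallel$ and $\nu_\perp$.

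Step (b) of Section 5.2 uses the fact that a droplet can move in two opposite directions. For critical families, the absence of such a motion doubles the exponent [18, 19]. We expect the same effect at a positive critical density.

**Conjecture 7.1.** *For the family consisting of three of the four spiral rules, $\log T_{\rm rel}=(\xi_\parallel/\xi_\perp)^{2+o(1)}$ as $q\downarrow q_c$.*

Theorems 1 and 2 show that two subcritical KCM with the same $q_c$ can diverge in qualitatively different ways. We do not know a criterion that decides, for a general subcritical family, which behaviour occurs.

## Appendix

*Proof of Proposition 3.1(b).* Partition each level divisible by $n$ into intervals of length $w_n$. By (3.2), an open path joins a given interval to the interval $i$ places away and $n$ levels higher with probability at most $\min(\sigma(w_n,n),Ce^{-c|i|})$. The sum of these bounds over $i$ is at most $C\sigma(w_n,n)^{1/2}$. By the independence of successive strips,
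$$\theta_{kn}\le\big(C\sigma(w_n,n)^{1/2}\big)^k.$$
If $n<\xi_\parallel$, letting $k\to\infty$ gives $\sigma(w_n,n)\ge c$.

By (3.2) again, a rectangle of width $Cw_n$ and height $n$ is then crossed by a healthy path with probability at least $c$. Disjoint rectangles are independent, which gives the second statement. ∎

*Proof of Proposition 3.1(a).* By Harris' inequality, $1-\sigma(im,n)\ge(1-\sigma(m,n))^i$ for positive integers $i$. In view of (3.1), it therefore suffices to find constants $k$ and $\eta>0$ such that
$$\sigma(w_n,kn)\le1-\eta\quad\text{for all even }n.$$
If $w=w_n$ is bounded, this is clear: infect all the sites just above the starting interval. Otherwise, fix an even integer $a\in[w/100,w/50]$.

Let $J$ be a large even constant and set $k=3J^2$. Suppose, for a contradiction, that $\sigma(w,kn)>1-\eta$. Below, $o(1)$ refers to $\eta\to0$ with $J$ fixed.

**Step 1: straight paths.** *Let $\mathcal T$ be a set of at most $2k+1$ levels in $[0,kn]$. With probability $1-o(1)$, there is an open path $\gamma$ from level $0$ to level $kn$ with $|\gamma(t)|\le a$ for all $t\in\mathcal T$.*

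For $\varphi:\mathcal T\to a\mathbb Z$ with $|\varphi|\le Ckw+a$, let $\mathcal E_\varphi$ be the event that an open path from level $0$ to level $kn$ is within distance $a$ of $\varphi$ on $\mathcal T$. The number of such functions $\varphi$ is bounded in terms of $J$.

By (3.1) and (3.2), with probability at least $1/2$ no open path from $[0,w]$ leaves $[-Ckw,Ckw]$ by level $kn$. If this decreasing event occurs and every $\mathcal E_\varphi$ fails, then no open path joins $[0,w]$ to level $kn$. Harris' inequality thus gives $\prod_\varphi\mu(\mathcal E_\varphi^c)\le2\eta$. Hence $\mu(\mathcal E_\varphi)=1-o(1)$ for some $\varphi$.

By translation and reflection, with probability $1-o(1)$ there are open paths $\gamma_s^\pm$ within distance $a$ of $\pm(\varphi-s)$ on $\mathcal T$, for every value $s$ of $\varphi$. The open path $\min_s\max(\gamma_s^+,\gamma_s^-)$ is then within distance $a$ of $\min_s|\varphi-s|=0$ on $\mathcal T$.

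**Step 2: slanted paths.** *There is $t_0\le n$ such that $\mu(R_{t_0}\ge10a)>c_0/4$.*

Suppose not. Let $\gamma$ be the rightmost open path from $(-\infty,12a]\times\{0\}$ to level $n$. By our supposition, $\mu(\gamma(t)\ge22a)\le c_0/4$ for every $t\le n$. By Step 1, translated by $11a$, we have $\gamma(0),\gamma(n)\ge10a$ with probability $1-o(1)$.

Take an independent configuration. By (3.2), with probability at least $c_0$ it contains an open path $\pi$ from $(-\infty,0]\times\{0\}$ to column $25a$, ending at some level $T\le n$. The level $T$ is independent of $\gamma$. Hence, with probability at least $c_0/2$, the path $\pi$ starts to the left of $\gamma$ and ends to its right, while $\gamma(n)\ge10a$.

Form a hybrid configuration that equals the first configuration on and to the right of $\gamma$, and the second one to its left. The event that $\gamma$ is a given path depends only on the sites on and to the right of that path. The hybrid therefore has law $\mu$.

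On the event above, follow $\pi$ until it meets $\gamma$, and then follow $\gamma$. This shows that $R_n\ge10a$ in the hybrid. Thus $\mu(R_n\ge10a)\ge c_0/2$, a contradiction.

**Step 3: long crossings.** Take $\mathcal T=\{in,\ in+t_0:0\le i<k\}\cup\{kn\}$. By Step 1, with probability $1-o(1)$ there are open paths $\gamma_0,\dots,\gamma_J$ such that $\gamma_i$ is within distance $a$ of $4ai$ on $\mathcal T$. Taking successive maxima, we may assume $\gamma_0\le\dots\le\gamma_J$.

For each $i<J$, consider the $J$ independent strips starting at the levels $sn$ with $iJ\le s<(i+1)J$. By Step 2, each of them contains, with probability at least $c_0/4$, an open path from $(-\infty,(4i-2)a]$ at level $sn$ to $[(4i+8)a,\infty)$ at level $sn+t_0$. Such a path leads from $\gamma_i$ to $\gamma_{i+1}$.

Set $m=aJ$ and $h=J^2n$. It follows that a rectangle of width $3m$ and height $h$ is crossed from left to right with probability at least $1-J(1-c_0/4)^J-o(1)$.

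Moreover, by (3.2), the path $\gamma_0$ stays in $[-m/2,m/2]$ except with probability $Cke^{-cJ}+o(1)$. A rectangle of width $m$ and height $3h$ is therefore also likely to be crossed vertically. Both crossing probabilities can be made arbitrarily close to $1$, by choosing $J$ large and then $\eta$ small.

**Step 4: renormalisation.** Call $(i,s)\in\mathbb L$ *good* if the following three open crossings exist:

- a vertical crossing of $[2im,(2i+1)m]\times[2sh,(2s+3)h]$;
- a left-to-right crossing of $[2im,(2i+3)m]\times[(2s+2)h,(2s+3)h]$;
- a right-to-left crossing of $[(2i-2)m,(2i+1)m]\times[(2s+2)h,(2s+3)h]$.

An infinite path of good sites yields an infinite open path. The good sites have an absolute range of dependence, so they percolate once their density is close enough to $1$ [22]. By Step 3 this is the case at $p$, and by continuity also at some $p'<p\le p_c$. This contradicts the definition of $p_c$. ∎
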